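\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{ppn}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ph}{\varphi}
\newcommand{\be}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The Coulomb gap in the lattice Coulomb glass]{Ground states and the Coulomb gap of the lattice Coulomb glass in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lattice Coulomb glass describes localized electrons which repel each other through the potential $1/r$, in a uniform neutralizing background and with independent random on-site energies. Efros and Shklovskii predicted in 1975 that its single-particle density of states vanishes at the Fermi level. Their argument assumes that occupied and empty sites of small energy are mixed in space, and a proof for this model has been missing. We prove that the gap exists in dimensions $d=2,3$, for Gaussian on-site energies of any variance and at any filling. The expected fraction of sites with energy within $\delta$ of the Fermi level is at most $\delta^{5/3-o(1)}$, uniformly in large volumes. This falls short of the conjectured bound $\delta^{d}$. We do obtain the conjectured exponent in a finite-size form: for bounded disorder, a sample of side $L$ has density of states $O(L^{1-d})$ at the Fermi level, on average over the chemical potential. One step of the main argument resembles the level-by-level comparison of energy and entropy that Ganguly and Sarkar developed around the ground states of the hierarchical Coulomb gas. The new ingredient is that a fractional test charge placed at a low-energy site can be located from the energies of the other sites.
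\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns ground states of electrons that are localized by disorder and interact through an unscreened Coulomb potential. The standard model, introduced by Efros \cite{E76}, gives each site $i$ of a box in $\Z^d$ an occupation number $n_i\in\{0,1\}$ and has energy
\begin{equation}\label{ham}
H_\ph(n)=\sum_i\ph_in_i+\frac12\sum_{i\ne j}\frac{(n_i-K)(n_j-K)}{|i-j|}.
\end{equation}
Here $K\in(0,1)$ is the density of a uniform background, and the on-site energies $\ph_i$ are independent random variables. We begin with a short account of the problem, and refer to \cite{MW,Sh} for surveys.

\subsection{The Coulomb gap}
The energy of a site is the cost of putting an electron there while all the other electrons stay fixed. The distribution of these energies in the ground state is the \emph{density of states} $g$. Following Pollak \cite{Po} and Srinivasan \cite{Sr}, Efros and Shklovskii \cite{ES} predicted that
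\begin{equation}\label{ES}
g(E)\le C|E|^{d-1},\qquad d=2,3,
\end{equation}
where $E$ is measured from the Fermi level. This vanishing of $g$ is called the \emph{Coulomb gap}, and it is the basis of their law of hopping conduction. A still stronger depletion is predicted in dimension three \cite{E76,ESS}.

The gap is seen in simulations \cite{BEGS,DLR,GP,Su} and in replica mean-field theory \cite{MP}. The derivation of \eqref{ES}, however, neglects correlations between low-energy sites, as \cite{MW} makes explicit, and such sites are known to cluster in simulations \cite{DLR}. To our knowledge, the only rigorous bound available for \eqref{ham} has been $g\le C$. This follows from an argument of Wegner \cite{We} and holds equally without the interaction.

\subsection{Ground states of Coulomb systems}
Chatterjee \cite{Ch} bounded charge fluctuations in the three-dimensional hierarchical Coulomb gas by estimating the cost of adding one particle. Ganguly and Sarkar \cite{GS} treated all higher dimensions. They first determined the ground states, by exchanging particles between boxes. They then went through the dyadic levels one at a time, weighing at each level the energy of a displacement of particles against the number of possible displacements. For Euclidean Coulomb systems there is no comparable description of ground states. A maximum principle going back to Lieb does give local information; see \cite{RNS}, and \cite{Th} for positive temperature.

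\subsection{Our contributions}
We study \eqref{ham}, where the ground state is unknown and the interaction has no hierarchical structure.
\begin{enumerate}
\item We prove that the Coulomb gap exists in the thermodynamic limit. In an averaged sense, $g(E)\le|E|^{2/3-o(1)}$ for $d=2,3$.
\item We prove the exponent $d-1$ of \eqref{ES} for the finite-size scaling of the density of states at the Fermi level, averaged over the chemical potential.
\end{enumerate}
The bound \eqref{ES} itself is not proved here. Our level-by-level count resembles that of \cite{GS}.

\section{Model definitions and main results}

Let $d\in\{2,3\}$ and $\Lambda=\{1,\dots,L\}^d$. A \emph{ground state} for $\ph\in\R^\Lambda$ is a minimizer of $H_\ph$ over $\{0,1\}^\Lambda$. The chemical potential is absorbed into $\ph$, so the Fermi level is $0$. When the $\ph_i$ are independent and have densities, the ground state is almost surely unique.

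\subsection{Notation}
The potential and the energy at a site $j$ are
\[
\Phi_j(n)=\sum_{i\ne j}\frac{n_i-K}{|i-j|},\qquad E_j(\ph,n)=\ph_j+\Phi_j(n).
\]
Let $\be_j$ be the indicator of $j$. Then
\begin{equation}\label{add}
H_\ph(n+\be_j)-H_\ph(n)=E_j(\ph,n)\qquad\text{whenever }n_j=0 .
\end{equation}
Thus in a ground state $E_j\ge0$ at empty sites and $E_j\le0$ at occupied sites. The integrated density of states is
\[
\cN_L(\delta)=L^{-d}\,\E\,\#\{j\in\Lambda:|E_j(\ph,n)|\le\delta\},
\]
where $n$ is the ground state. In these terms \eqref{ES} reads $\cN_L(\delta)\le C\delta^d$, while Wegner's bound is $\cN_L(\delta)\le C\delta$.

The \emph{particle--hole symmetry} $(n,K,\ph)\mapsto(1-n,1-K,-\ph)$ preserves ground states and changes the signs of $\Phi_j$ and $E_j$. We write $\pi_V$ for the orthogonal projection onto a subspace $V$. Positive constants $C,c$ may change from line to line.

\subsection{Statements of the theorems}
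Our main result is the following.

\begin{maintheorem}[The Coulomb gap]\label{gap}
Let $d\in\{2,3\}$, $K\in(0,1)$, $\sigma>0$ and $W\ge0$. Suppose that the $\ph_i$ are independent Gaussian variables with variance $\sigma^2$ and means in $[-W,W]$. For every $\alpha<5/3$ there is $C=C(\alpha,K,\sigma,W)$ such that
\[
\cN_L(\delta)\le C\delta^{\alpha}\qquad\text{for all }\delta\in(0,1)\text{ and }L\ge\delta^{-2}.
\]
In particular, $\lim_{\delta\downarrow0}\limsup_{L\to\infty}\cN_L(\delta)/(2\delta)=0$.
\end{maintheorem}

There is no condition on the strength of the disorder. Gaussian on-site energies are a common choice in the physics literature \cite{GP,MP,Su}. Since the means are arbitrary, the theorem also covers, by conditioning, any bounded disorder to which an arbitrarily weak independent Gaussian noise is added.

In a finite sample the gap is expected to be cut off at energies of order $1/L$; see \cite{BEGS,KPS}. Then \eqref{ES} predicts a density of states $O(L^{1-d})$ at the Fermi level. Our second result proves this on average. Let $\cN_L(\delta;\mu)$ denote $\cN_L(\delta)$ for the on-site energies $\ph_i-\mu$.

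\begin{maintheorem}[The Efros--Shklovskii exponent in finite samples]\label{finite}
Let $d\in\{2,3\}$, and let the $\ph_i$ be independent with densities. For an absolute constant $C$ and all $L\geq1$,
\[
\limsup_{\delta\downarrow0}\ \int_{-1}^1\frac{\cN_L(\delta;\mu)}{2\delta}\,d\mu\le C\Big(1+\E\max_{i\in\Lambda}|\ph_i|\Big)L^{1-d}.
\]
\end{maintheorem}

For $\ph_i$ uniform on $[-W,W]$, the right side is at most $C(1+W)L^{1-d}$. The limits in $\delta$ and $L$ are taken in opposite orders in the two theorems, and the second is much easier to prove.

\section{Ideas of the proofs}\label{ideas}

This section is informal. We first recall the argument of \cite{ES}. Moving an electron from $i$ to $j$ costs $E_j-E_i-1/|i-j|$, which is nonnegative in a ground state. So an occupied site and an empty site with energies in $[-\delta,\delta]$ are at distance at least $1/(2\delta)$. If the two kinds of sites are well mixed, their density is $O(\delta^d)$.

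But nothing in this argument keeps sites of the \emph{same} kind apart, and the objection is a real one. If $K=0$ and the $\ph_i$ are uniform on $[0,1]$, then the ground state is empty, all stability inequalities hold, and $g$ is constant down to the Fermi level. A proof must therefore rule out large clusters of empty sites of energy at most $\delta$. We call such sites \emph{soft}. Resampling the disorder to fill one of them does not help directly, since this may set off a rearrangement that we cannot control. We proceed in three steps.

\begin{enumerate}
\item \emph{Insert a fraction of a charge.} If $j$ is soft, then inserting an electron at $j$ can be followed by a rearrangement gaining at most $\delta$. By concavity, the same holds for a test charge $\lambda\in(0,1)$. Such a charge amounts to adding $\lambda/|i-j|$ to each $\ph_i$. It raises the energy of every other soft site $i$ to $\lambda/|i-j|$, with an error of order $\delta$.

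\item \emph{Recover its position.} These raised energies reveal where the charge is. A soft site at distance $r$ from $j$ locates it, in one direction, to precision $\delta r^2/\lambda$. On the other hand, take $\lambda$ slightly below $\delta^{1-2/d}$. Then the Gaussian laws obtained by inserting the charge at different sites of a cube of side $\delta^{-2/d}$ are comparable. Hence the fraction of sites that are compatible with one shifted disorder bounds the probability of the cluster.

\item \emph{Compare level by level.} As in \cite{GS}, we split the scales into levels and multiply the resulting estimates. At each level, the entropy of the cluster is governed by the number $k$ of independent directions in which it spreads. The energy inequality of step (2) then constrains the position of $j$ in the same $k$ directions. Since $r\mapsto r^2$ doubles lengths on the logarithmic scale, the entropy of the cluster is paid back twice.
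\end{enumerate}

Suppose that the cube contains $m$ soft sites, so that their density is $m\delta^2$. Step (3) bounds this density by $\delta m^{-2}$, where the factor $\delta$ comes from the variable $\ph_j$ itself. Hence $m\lesssim\delta^{-1/3}$, and the density is at most about $\delta^{5/3}$.

Shifting the disorder and using concavity of the energy is a familiar device, for instance from \cite{AW}. The covering estimate in step (3) is the standard one for sets satisfying a cone condition \cite{Ma}.

\subsection{Further remarks}
The main remaining problem is to replace $5/3$ by $d$ in Theorem \ref{gap}. Our argument gains nothing from scales below the precision reached in step (2), and in dimension three it is further limited by the small size of $\lambda$. It also does not cover purely uniform disorder in the thermodynamic limit, because that law is not stable under the shifts in step (2).

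\subsection{Organization of the article}
Section \ref{pot} bounds the potential of a ground state. Section \ref{key} proves Theorem \ref{gap}, and Section \ref{fin} proves Theorem \ref{finite}.

\section{The potential of a ground state}\label{pot}

The next estimate is deterministic. Its proof is a version of Lieb's maximum principle argument \cite{RNS}, with a barrier added to make it local.

\begin{ppn}\label{maxp}
Let $n$ be a ground state for some $\ph\in\R^\Lambda$.
\begin{enumerate}
\item[(a)] $\big|\sum_i(n_i-K)\big|\le2L\,\big(11+\max_i|\ph_i|\big)$.
\item[(b)] Let $x\in\Lambda$ and $D\ge1$, and suppose that $\Lambda$ contains all points of $\Z^d$ within distance $D$ of $x$. Then, for a constant $c=c(K)>0$,
\[
|\Phi_x(n)|\le15+\max_{i\in\Lambda}\Big(|\ph_i|-c\min(|i-x|,D)^{1/2}\Big).
\]
\end{enumerate}
\end{ppn}

\begin{proof}
Regard $\Z^d$ as a subset of $\R^3$. Let $G(z)=\min(4,1/|z|)$, the Newtonian potential of a unit charge spread on the sphere of radius $1/4$. Given numbers $\eta_i\in[0,K]$, put
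\[
q_i=n_i-K+\eta_i,\qquad U(z)=\sum_{i\in\Lambda}q_iG(z-i),\qquad w(z)=\sum_{i\in\Lambda}\eta_iG(z-i).
\]
We claim that
\begin{equation}\label{sup}
U^*:=\sup_{\R^3}U\le11+\max_{i\in\Lambda}\big(|\ph_i|+w(i)\big).
\end{equation}
We may assume $U^*>0$. The function $U$ is continuous, vanishes at infinity, and is subharmonic away from the spheres with $q_i>0$. So $U^*$ is attained at a point $z^*$ with $|z^*-i|=1/4$ for some $i$ with $q_i>0$. Since $\eta_i\le K$, this site is occupied, and hence $\Phi_i(n)\le|\ph_i|$.

The function $f=U^*-U+q_iG(\cdot-i)$ is nonnegative, and it is harmonic in the open ball of radius $3/4$ about $i$. Also $f(z^*)=4q_i\le4$. Harnack's inequality gives $f(i)\le\frac83f(z^*)<11$. Since $f(i)\ge U^*-\Phi_i(n)-w(i)$, this proves \eqref{sup}.

For (a), take $\eta=0$. The average of $U$ over the sphere of radius $2L$ about the centre of $\Lambda$ is $\sum_i(n_i-K)/(2L)$. This gives the upper bound, and particle--hole symmetry gives the lower bound.

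For (b), translate so that $x=0$, and take $\eta_y=K(1+|y|)^{-1/2}\mathbf 1_{\{|y|\le D\}}$ for $y\in\Z^d$. Since $w$ is even, for $z\in\Z^d$ we have
\[
2\big(w(0)-w(z)\big)=\sum_{y\in\Z^d}(\eta_y-\eta_{y-z})\big(G(y)-G(y-z)\big).
\]
Every term is nonnegative, because $\eta$ and $G$ are both nonincreasing functions of the norm. Let $z\ne0$ and $\rho=\min(|z|,D)\ge1$. There are at least $c\rho^d$ lattice points with $|y|\le\rho/8$, and each has $|y-z|\ge7\rho/8$. For these, the first factor is at least $c\rho^{-1/2}$ and the second is at least $2/\rho$. Therefore
\[
w(0)-w(z)\ge c\rho^{d-3/2}\ge c\rho^{1/2}.
\]
Combining this with \eqref{sup} and $U(0)\ge\Phi_0(n)-4+w(0)$ bounds $\Phi_0(n)$ from above. The lower bound follows by symmetry.
\end{proof}

\begin{lem}\label{tail}
Under the assumptions of Theorem \ref{gap}, let $x\in\Lambda$ satisfy $\dist(x,\Z^d\setminus\Lambda)>\sqrt L$. Then the ground state satisfies
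\[
\P(|\Phi_x(n)|>u)\le Ce^{-cu^2}\qquad(u\ge0),
\]
where $C,c$ depend only on $K,\sigma,W$.
\end{lem}

\begin{proof}
We may assume $u\ge2(15+W)$. By Proposition \ref{maxp}(b) with $D=\sqrt L$ and a union bound, the probability is at most
\[
\sum_{i\in\Lambda}2\exp\Big(-\frac{u^2/4+c^2\min(|i-x|,\sqrt L)}{2\sigma^2}\Big)\le Ce^{-cu^2}\big(1+L^de^{-c\sqrt L}\big).
\]
The last factor is bounded uniformly in $L$.
\end{proof}

\section{Counting soft sites}\label{key}

This section proves Theorem \ref{gap}, and it is arranged as follows.
\begin{enumerate}
\item Subsection \ref{s1} fixes the scales, records two elementary lemmas, and defines the type of a site, which describes the soft sites around it.
\item Subsection \ref{s2} contains the key energy estimate, Lemma \ref{excl}.
\item Subsection \ref{s3} turns it into two deterministic counts, by going through the levels.
\item Subsection \ref{s4} combines the two counts with a shift of the Gaussian disorder.
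\end{enumerate}

By particle--hole symmetry it is enough to count empty sites. The set of \emph{soft} sites is
\[
\cS(\ph,n)=\{i\in\Lambda:n_i=0,\ E_i(\ph,n)\le\delta\}.
\]
When $\ph$ is random and $n$ is its ground state, we just write $\cS$.

\subsection{Some useful lemmas}\label{s1}
Fix an integer $T\ge9$ with $5/3-7/T\ge\alpha$, and set
\begin{equation}\label{param}
B=\delta^{-1/(dT)},\qquad \lambda=B^{-(d-2)T-1},\qquad S=T-8.
\end{equation}
Note that $\delta=B^{-dT}$ and $\delta/\lambda=B^{1-2T}$. Throughout this section, constants may depend on $K,\sigma,W$ and $T$. Since $\cN_L\le1$, we may assume that $\delta$ is small, and hence that $B$ exceeds any such constant.

We work in a lattice cube $Q\subset\Lambda$ of side $\lfloor B^{2T-8}/2\rfloor$. It satisfies
\begin{equation}\label{cube}
\operatorname{diam}Q\le B^{T+S}=B^{2S+8},\qquad cB^{d(2S+8)}=c\,\delta^{-2}B^{-8d}\le|Q|\le\delta^{-2}.
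\end{equation}

The first lemma is a many-site form of Wegner's estimate \cite{We}.

\begin{lem}\label{wegner}
For every $A\subset\Lambda$ we have $\P(A\subset\cS)\le(\delta/\sigma)^{|A|}$.
\end{lem}

\begin{proof}
Let $n^A$ be the almost surely unique minimizer of $H_\ph$ among configurations vanishing on $A$. It does not depend on $(\ph_j)_{j\in A}$. If $A\subset\cS$, then $n^A$ is the ground state, and $\ph_j+\Phi_j(n^A)\in[0,\delta]$ for all $j\in A$. Now integrate over $(\ph_j)_{j\in A}$.
\end{proof}

The second lemma measures the entropy of one level.

\begin{lem}\label{cover}
Let $0<\rho\le\rho'$, let $V\subset\R^d$ be a subspace of dimension $k$, and let $A\subset\R^d$ have diameter at most $\rho'$. Suppose that
\[
|\pi_V(x-y)|\ge\tfrac12|x-y|\qquad\text{for all }x,y\in A\text{ with }|x-y|>\rho.
\]
Then $A$ can be partitioned into at most $C(\rho'/\rho)^k$ sets of diameter at most $\rho$.
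\end{lem}

\begin{proof}
Tile $V$ by cubes of diameter $\rho/2$, and group the points of $A$ according to the cube containing their projection. At most $C(\rho'/\rho)^k$ cubes are used. By hypothesis, two points of one group are at distance at most $\rho$. If $k=0$, the hypothesis says that $A$ itself has diameter at most $\rho$.
\end{proof}

We next classify the directions in which a set spreads. For $0\le k\le d$, a \emph{$k$-frame} is a tuple $u=(u_1,\dots,u_k)$ of unit vectors in $\R^d$ such that each $u_a$ is at distance at least $1/4$ from the span of the preceding ones. Let $V(u)$ be its span. The $k$-frames form a compact set, on which $\pi_{V(u)}$ is continuous. So there is $\theta\in(0,1]$ such that, for every $k$-frame with $k\ge1$,
\begin{equation}\label{theta}
\max_a|\langle u_a,v\rangle|\ge\theta\,|\pi_{V(u)}v|\qquad(v\in\R^d).
\end{equation}
For the same reason there is a finite set $\cT$ of frames with the following property. Each $k$-frame $u$ has a $k$-frame $f\in\cT$ with $|u_a-f_a|\le\theta/8$ for all $a$ and $\|\pi_{V(u)}-\pi_{V(f)}\|\le1/4$. Both $\theta$ and $\cT$ depend only on $d$.

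\begin{defn}\label{type}
For $A\subset\Lambda$, $j\in\Lambda$ and a \emph{level} $s\in\{0,\dots,S-1\}$, let
\[
\mathcal U_s=\Big\{\frac{i-j}{|i-j|}:\ i\in A,\ B^{T+s}<|i-j|\le B^{T+s+1}\Big\}.
\]
We say that $j$ has \emph{type} $\tau=(f^0,\dots,f^{S-1})\in\cT^S$ relative to $A$ if, for every level $s$:
\begin{enumerate}
\item[(T1)] each element of $\mathcal U_s$ is within distance $1/2$ of $V(f^s)$;
\item[(T2)] each vector of the frame $f^s$ is within distance $\theta/8$ of an element of $\mathcal U_s$.
\end{enumerate}
We write $k_s=\dim V(f^s)$ and $\kappa(\tau)=\sum_sk_s\le dT$.
\end{defn}

Every site has at least one type. Indeed, choose a maximal frame $u$ from $\mathcal U_s$. All of $\mathcal U_s$ lies within $1/4$ of $V(u)$, so the frame $f\in\cT$ approximating $u$ satisfies (T1) and (T2). The type does not depend on whether $j\in A$.

\subsection{Key estimate: locating a fractional charge}\label{s2}
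We single out those properties of a soft site which survive an increase of its own on-site energy.

\begin{defn}\label{F}
For $j\in Q$ and $\tau\in\cT^S$, let $F_j^\tau$ be the set of $\ph\in\R^\Lambda$ for which there is a configuration $n$, called a \emph{witness}, such that:
\begin{enumerate}
\item[(F1)] $n$ is a ground state for $\ph$, and $n_j=0$;
\item[(F2)] $H_\ph(m)-H_\ph(n)+\Phi_j(m)-\Phi_j(n)\ge-\delta$ for every configuration $m$ with $m_j=0$;
\item[(F3)] $|\Phi_y(n)|\le B$ for all $y\in Q$;
\item[(F4)] $j$ has type $\tau$ relative to $\cS(\ph,n)$.
\end{enumerate}
\end{defn}

The set $F_j^\tau$ is Borel, being a finite union of sets defined by linear inequalities. Increasing $\ph_j$ preserves (F1) and does not affect (F2)--(F4). Moreover,
\begin{equation}\label{softF2}
\text{(F2) holds whenever $n$ is a ground state and }j\in\cS(\ph,n).
\end{equation}
Indeed, \eqref{add} gives $H_\ph(m)+\ph_j+\Phi_j(m)\ge H_\ph(n)$, while $\ph_j\le\delta-\Phi_j(n)$.

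Define the potential $h_j\in\R^\Lambda$ of a test charge at $j$ by
\[
h_j(i)=\frac1{|i-j|}\quad(i\ne j),\qquad h_j(j)=2B.
\]
The next lemma compares two ways of writing the same disorder $\psi$ as the result of inserting a test charge.

\begin{lem}\label{excl}
Let $\psi\in\R^\Lambda$, and let $j\ne j'$ be sites of $Q$. Suppose that $\psi-\lambda h_j\in F_j^\tau$ with witness $n$, and that $\psi-\lambda h_{j'}\in F_{j'}^\tau$. Then every $i\in\cS(\psi-\lambda h_j,n)\setminus\{j,j'\}$ satisfies
\[
\frac1{|i-j'|}\le\frac1{|i-j|}+\frac{3\delta}{\lambda}.
\]
\end{lem}

\begin{proof}
Let $n'$ be a witness for $j'$, and put
\[
\Delta=H_\psi(n')-H_\psi(n),\qquad a=\langle h_j,n'-n\rangle,\qquad a'=\langle h_{j'},n'-n\rangle.
\]
We first show that
\begin{equation}\label{two}
\Delta-\lambda a\ge0,\qquad \Delta+(1-\lambda)a\ge-\delta.
\end{equation}
The first inequality holds because $n$ is a ground state for $\psi-\lambda h_j$. For the second, note that
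\[
a=\Phi_j(n')-\Phi_j(n)+2Bn'_j.
\]
If $n'_j=0$, the second inequality is exactly (F2) with $m=n'$. If $n'_j=1$, then $a\ge0$ by (F3) for $n$ and $n'$, so it follows from the first.

Multiplying the two inequalities in \eqref{two} by $1-\lambda$ and $\lambda$ and adding them gives $\Delta\ge-\lambda\delta$. Exchanging the roles of $j$ and $j'$ in the second inequality gives $-\Delta-(1-\lambda)a'\ge-\delta$. Hence $(1-\lambda)a'\le(1+\lambda)\delta$, and so $a'\le3\delta$ because $\lambda\le1/2$. Therefore $n$ is almost a ground state for $\ph'=\psi-\lambda h_{j'}$:
\[
H_{\ph'}(n)-H_{\ph'}(n')=-\Delta+\lambda a'\le4\lambda\delta\le2\delta.
\]
Finally, we use $n+\be_i$ as a competitor for $n'$. By \eqref{add},
\begin{align*}
0\le H_{\ph'}(n+\be_i)-H_{\ph'}(n')
&\le2\delta+E_i(\psi-\lambda h_j,n)+\lambda\big(h_j(i)-h_{j'}(i)\big)\\
&\le3\delta+\lambda\Big(\frac1{|i-j|}-\frac1{|i-j'|}\Big).
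\end{align*}
This is the claim.
\end{proof}

\subsection{Entropy versus energy, level by level}\label{s3}
We give two counts in terms of $\kappa(\tau)$. The first says that a cluster spreading in few directions is small. Call a set $A\subset\Lambda$ \emph{sparse} if every closed ball of radius $B^{T-1}$ centred at a site of $Q$ contains fewer than $4T$ points of $A$.

\begin{ppn}\label{count1}
If $A$ is sparse, then at most $CB^{\kappa(\tau)+d}$ points of $A\cap Q$ have type $\tau$ relative to $A$.
\end{ppn}

\begin{proof}
Let $A_\tau$ be the set of these points. Suppose that $j,j'\in A_\tau$ and $B^{T+s}<|j-j'|\le B^{T+s+1}$. By (T1),
\[
|\pi_{V(f^s)}(j-j')|\ge\tfrac12|j-j'|.
\]
So by Lemma \ref{cover}, every subset of $A_\tau$ of diameter at most $B^{T+s+1}$ splits into at most $CB^{k_s}$ sets of diameter at most $B^{T+s}$.

Starting from \eqref{cube}, apply this for $s=S-1,\dots,0$. We obtain at most $CB^{\kappa(\tau)}$ sets of diameter at most $B^T$. Each splits into at most $CB^d$ sets of diameter at most $B^{T-1}$, and each of those has fewer than $4T$ points.
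\end{proof}

The second count says that a cluster spreading in many directions leaves few positions for the test charge.

\begin{ppn}\label{count2}
For every $\psi\in\R^\Lambda$, the set
\[
\cJ^\tau(\psi)=\{j\in Q:\psi-\lambda h_j\in F_j^\tau\}
\]
has at most $CB^{-2\kappa(\tau)}|Q|$ elements.
\end{ppn}

\begin{proof}
Fix a level $s$, and write $f=f^s$ and $V=V(f)$. Let $j,j'\in\cJ^\tau(\psi)$ be such that $v=j'-j$ satisfies
\begin{equation}\label{range}
B^{2s+4}<|v|\le B^{2s+6}.
\end{equation}
We claim that $|\pi_{V^\perp}v|\ge|v|/2$. This is clear if $k_s=0$.

Otherwise, let $n$ be a witness for $j$, and fix $a\le k_s$. By (F4) and (T2), there is a site $i=j+ru$ in $\cS(\psi-\lambda h_j,n)$ with
\[
|u|=1,\qquad|u-f_a|\le\theta/8,\qquad B^{T+s}<r\le B^{T+s+1}.
\]
Since $s\le T-9$, we have $r\ge B^3|v|$, and in particular $i\ne j'$. Put $\gamma=3\delta/\lambda=3B^{1-2T}$. By Lemma \ref{excl},
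\[
r^2-2r\langle u,v\rangle+|v|^2=|i-j'|^2\ge\frac{r^2}{(1+\gamma r)^2}\ge r^2-2\gamma r^3.
\]
Since $\gamma r^2\le3B^{2s+3}<3|v|/B$, it follows for large $B$ that
\[
\langle u,v\rangle\le\gamma r^2+\frac{|v|^2}{2r}\le\frac{4|v|}B\le\frac\theta8|v|.
\]
Thus $\langle f_a,v\rangle\le\theta|v|/4$. The site $j'$ has the same type, so exchanging $j$ and $j'$ gives $\langle f_a,-v\rangle\le\theta|v|/4$ as well. By \eqref{theta} we get $|\pi_Vv|\le|v|/4$, which proves the claim.

By Lemma \ref{cover} applied with $V^\perp$, every subset of $\cJ^\tau(\psi)$ of diameter at most $B^{2s+6}$ therefore splits into at most $CB^{2(d-k_s)}$ sets of diameter at most $B^{2s+4}$. Using \eqref{cube}, first cut $\cJ^\tau(\psi)$ into at most $CB^{4d}$ sets of diameter at most $B^{2S+4}$. Then apply the last statement for $s=S-1,\dots,0$. The final sets have diameter at most $B^4$, so each contains at most $CB^{4d}$ sites. Altogether,
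\[
|\cJ^\tau(\psi)|\le CB^{8d}\prod_{s=0}^{S-1}B^{2(d-k_s)}=CB^{d(2S+8)-2\kappa(\tau)}\le CB^{-2\kappa(\tau)}|Q|.\qedhere
\]
\end{proof}

\subsection{Shifting the disorder: proof of Theorem \ref{gap}}\label{s4}
We first turn Proposition \ref{count2} into a probability estimate.

\begin{lem}\label{shift}
For every $\tau\in\cT^S$,
\[
\frac1{|Q|}\sum_{j\in Q}\P(\ph\in F_j^\tau)\le CB^{2d-2\kappa(\tau)}.
\]
\end{lem}

\begin{proof}
Fix $x\in Q$, and let $v_j=\lambda(h_x-h_j)$ for $j\in Q$. We check that $\|v_j\|_2\le C$, uniformly in $L$. Put $R=B^{2T}\ge\operatorname{diam}Q$. The sites within distance $2R$ of $x$ contribute at most $C(B^2+R^{d-2}\log R)$ to $\|h_x-h_j\|_2^2$. At every other site $|h_x(i)-h_j(i)|\le CR/|i-x|^2$, so those sites contribute at most $CR^{d-2}$. Since $\lambda^2=B^{-2}R^{2-d}$, the bound follows.

For $v\in\R^\Lambda$, let
\[
Z=\exp\Big(-\frac{\langle v,\ph-\E\ph\rangle}{\sigma^2}-\frac{\|v\|_2^2}{2\sigma^2}\Big).
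\]
For any Borel set $F$, a change of variables and H\"older's inequality give
\[
\P(\ph\in F)=\E\big[Z\,\mathbf 1_F(\ph+v)\big]\le e^{(T-1)\|v\|_2^2/(2\sigma^2)}\,\P(\ph+v\in F)^{1-1/T}.
\]
Apply this with $v=v_j$ and $F=F_j^\tau$. The event $\{\ph+v_j\in F_j^\tau\}$ says that $j\in\cJ^\tau(\psi)$, where $\psi=\ph+\lambda h_x$ is the same for all $j$. By Jensen's inequality and Proposition \ref{count2},
\[
\frac1{|Q|}\sum_{j\in Q}\P(\ph\in F_j^\tau)\le C\Big(\frac{\E|\cJ^\tau(\psi)|}{|Q|}\Big)^{1-1/T}\le CB^{-2\kappa(\tau)(1-1/T)}.
\]
It remains to use $\kappa(\tau)\le dT$.
\end{proof}

Let $G_j^\tau$ be the event that $j\in\cS$, that $j$ has type $\tau$ relative to $\cS$, and that the ground state satisfies (F3). Integrating over $\ph_j$ gains a further factor of nearly $\delta$.

\begin{lem}\label{own}
For $j\in Q$ we have $\P(G_j^\tau)\le C\delta B\,\P(\ph\in F_j^\tau)$.
\end{lem}

\begin{proof}
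Condition on $(\ph_i)_{i\ne j}$. Let $n^{\{j\}}$ be the constrained minimizer from the proof of Lemma \ref{wegner}, and put $t=-\Phi_j(n^{\{j\}})$. Suppose that $G_j^\tau$ occurs for some value of $\ph_j$, since otherwise there is nothing to prove.

For every such value the ground state is $n^{\{j\}}$, so $\ph_j\in[t,t+\delta]$, and $|t|\le B$ by (F3). By \eqref{softF2}, such a value gives $\ph\in F_j^\tau$. Increasing $\ph_j$ preserves this property, so $\ph\in F_j^\tau$ for all $\ph_j\ge t+\delta$.

The logarithmic derivative of the density of $\ph_j$ is at most $CB$ in absolute value on $[t,t+2/B]$. So the density varies by a bounded factor on this interval. As $\delta\le1/B$, we conclude that
\[
\P\big(\ph_j\in[t,t+\delta]\big)\le C\delta B\;\P\big(\ph_j\in[t+\delta,t+\delta+1/B]\big),
\]
where $t$ is held fixed. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
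Tile $\Z^d$ by cubes of side $\lfloor B^{2T-8}/2\rfloor$. This side is at most $\delta^{-1}\le\sqrt L$. Call a cube \emph{interior} if its distance to $\Z^d\setminus\Lambda$ exceeds $\sqrt L$. The fraction of sites of $\Lambda$ outside the interior cubes is at most $CL^{-1/2}\le C\delta$. By Lemma \ref{wegner}, these sites contribute at most $C\delta^2$ to $L^{-d}\E|\cS|$.

Fix an interior cube $Q$. Let $\Omega$ be the event that $\cS$ is sparse and that the ground state satisfies (F3). By Lemmas \ref{wegner} and \ref{tail} and a union bound,
\[
\P(\Omega^c)\le|Q|\big(C\delta B^{d(T-1)}\big)^{4T}+C|Q|e^{-cB^2}\le C\delta^2.
\]
Here we used $\delta B^{d(T-1)}=B^{-d}=\delta^{1/T}$ and $|Q|\le\delta^{-2}$. Since every site has a type,
\[
\frac{\E|\cS\cap Q|}{|Q|}\le C\delta^2+\sum_{\tau\in\cT^S}p_\tau,\qquad\text{where}\quad p_\tau=\frac1{|Q|}\sum_{j\in Q}\P(G_j^\tau\cap\Omega).
\]
We have two bounds on $p_\tau$. Proposition \ref{count1} and \eqref{cube} give
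\[
p_\tau\le C\delta^2B^{9d+\kappa(\tau)},
\]
while Lemmas \ref{shift} and \ref{own} give
\[
p_\tau\le C\delta B^{2d+1-2\kappa(\tau)}.
\]
Multiplying the square of the first by the second eliminates $\kappa(\tau)$, and yields $p_\tau^3\le C\delta^5B^{21d}$. Hence
\[
p_\tau\le C\delta^{5/3}B^{7d}=C\delta^{5/3-7/T}\le C\delta^\alpha.
\]
The number of types depends only on $d$ and $T$. Summing over types and over interior cubes gives $L^{-d}\E|\cS|\le C\delta^\alpha$. Particle--hole symmetry gives the same bound for occupied sites with $E_j\ge-\delta$, and the proof is complete.
\end{proof}

\section{The Fermi level of a finite sample}\label{fin}

We prove Theorem \ref{finite} by counting the steps at which electrons enter the sample as $\mu$ increases. This sequence of addition energies is studied numerically in \cite{KPS}.

Almost surely the following two statements hold. For each $N$ there is a unique minimizer $n^N$ of $H_\ph$ among configurations with $N$ electrons. For each configuration $n$, the numbers $E_j(\ph,n)$, $j\in\Lambda$, are distinct. Fix such a $\ph$.

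Let $I_N$ be the set of $\mu\in[-1,1]$ for which $n^N$ is a ground state for $\ph-\mu$. The sets $I_N$ are closed intervals, possibly empty, and they cover $[-1,1]$. By Proposition \ref{maxp}(a), the number $M$ of nonempty ones satisfies
\begin{equation}\label{steps}
M\le1+4L\big(12+\max_i|\ph_i|\big).
\end{equation}

Consider a nonempty interval $I_N=[a,b]$, and write $E_j=E_j(\ph,n^N)$. Stability at $\mu=b$ shows that $E_j\ge b$ at every empty site. For such a site, the set of $\mu\in I_N$ with $|E_j-\mu|\le\delta$ has length at most $\delta$, and it is empty unless $E_j\le b+\delta$. The same holds for an occupied site, with the condition $a-\delta\le E_j\le a$. Because the $E_j$ are distinct, at most one site of each kind contributes once $\delta$ is small enough.

Let $Y_\delta(\mu)$ be the number of sites with $|E_j-\mu|\le\delta$ in the ground state for $\ph-\mu$. We have shown that
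\[
\limsup_{\delta\downarrow0}\frac1{2\delta}\int_{-1}^1Y_\delta(\mu)\,d\mu\le M.
\]
The same argument bounds the expression under the $\limsup$ by the constant $(L^d+1)L^d$ for all $\delta$. So the reverse Fatou lemma and Fubini's theorem apply, and
\[
\limsup_{\delta\downarrow0}\int_{-1}^1\frac{\cN_L(\delta;\mu)}{2\delta}\,d\mu\le L^{-d}\,\E M.
\]
Together with \eqref{steps}, this proves Theorem \ref{finite}.\qed

\end{document}
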